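\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\CB}{\mathcal B}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bS}{\mathbf S}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Monomial configurations in the plane]{Quasipolynomial bounds for monomial configurations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

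\begin{document}

\begin{abstract}
Let $P_1,\dots,P_m\in\Z[y]$ be monomials of distinct positive degrees, and let each of $e_1,\dots,e_m$ be $(1,0)$ or $(0,1)$. We prove that, for large $N$, every subset of $\{1,\dots,N\}^2$ of density at least $\exp(-(\log N)^c)$ contains a configuration $x,x+P_1(y)e_1,\dots,x+P_m(y)e_m$ with $y\neq0$. Any number of points is allowed on each axis. The best earlier bound for this family was a power of $\log N$. The main step is a multilinear Weyl estimate that holds relative to a sparse bipartite graph.
\end{abstract}

\maketitle

\section{Introduction}

Szemer\'edi's theorem is now known with quasipolynomial bounds: a subset of $[N]=\{1,\dots,N\}$ with no $k$-term arithmetic progression has density $O(\exp(-(\log N)^{c_k}))$. This is due to Kelley and Meka \cite{KM} for $k=3$ and to OpenAI \cite{OAI1} for all $k$. Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} proved a bound of the same shape for corners in the plane.

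Bergelson and Leibman \cite{BL} showed that a set of positive density in $\Z^D$ contains every polynomial configuration without constant terms. For nonlinear configurations with many points, the known bounds in their theorem are much weaker. The results closest to this paper are the following.

\begin{itemize}
\item For the two-point pattern $x,x+y^2$, Green and Sawhney \cite{GS} obtained the density bound $\exp(-c\sqrt{\log N})$, and OpenAI \cite{OAI2} obtained $N^{-c}$.
\item For $x,x+y,x+y^2$, Peluse and Prendiville \cite{PP} obtained $(\log N)^{-c}$. This pattern is also the subject of the recent preprint \cite{Zh}.
\item For polynomials of distinct degrees in one dimension, Peluse \cite{Pe} obtained $(\log\log N)^{-c}$, and Shao and Wang \cite{SW} improved this to $(\log N)^{-c}$. A version with shifted prime differences is in \cite{KMTT}.
\item For $x,x+(y,0),x+(0,y^2)$, Peluse, Prendiville and Shao \cite{PPS} obtained $(\log N)^{-c}$. Guo, Miao and Zhan \cite{GMZ} extended this to monomials of distinct degrees in any dimension, using the inverse theorem of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}.
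\end{itemize}

Throughout the paper we fix distinct positive integers $d_1,\dots,d_m$ with maximum $d$, nonzero integers $c_1,\dots,c_m$, and vectors $e_1,\dots,e_m\in\{(1,0),(0,1)\}$. We write $P_i(y)=c_iy^{d_i}$ and study the configuration
\begin{equation}\label{config}
x,\quad x+P_1(y)e_1,\quad\dots,\quad x+P_m(y)e_m\qquad(x\in\Z^2,\ y\geq1).
\end{equation}

\begin{theorem}[Density bound]\label{thm:density}
There is $c>0$, depending only on the configuration, such that every $A\subset[N]^2$ containing no configuration \eqref{config} satisfies
\[
|A|\ll N^2\exp\bigl(-(\log N)^c\bigr).
\]
\end{theorem}

This follows at once from a lower bound for the number of configurations.

\begin{theorem}[Counting bound]\label{thm:count}
There is $C$, depending only on the configuration, such that the following holds. If $0<\delta\leq1/2$ and $N\geq\exp(\log^C(2/\delta))$, then every $A\subset[N]^2$ with $|A|\geq\delta N^2$ contains \eqref{config} for at least
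\[
\exp\bigl(-\log^C(2/\delta)\bigr)N^{2+1/d}
\]
pairs $(x,y)$.
\end{theorem}

Unlike $(\log N)^{-c}$ with $c$ small, the bound of Theorem \ref{thm:density} is summable over dyadic $N$ and lies below the density of pairs of primes. These two remarks, and the choice $e_1=\dots=e_m$, give the following.

\begin{corollary}
\begin{enumerate}[\rm(i)]
\item A set $A\subset\mathbb N^2$ with $\sum_{x\in A}|x|^{-2}=\infty$ contains every configuration \eqref{config}.
\item So does every set of positive relative upper density in the set of pairs of primes.
\item A subset of $[N]$ with no progression $x,x+c_1y^{d_1},\dots,x+c_my^{d_m}$, $y\geq1$, has size $O(N\exp(-(\log N)^c))$.
\end{enumerate}
\end{corollary}

Here is the idea of the proof. The inverse theorem reduces the count to rational frequencies with denominators up to $\delta^{-O(1)}$. Making $y$ divisible by all of these requires $N\geq\exp(\delta^{-O(1)})$, which is a polylogarithmic bound. We make $y$ divisible only by the primes up to a power of $\log(1/\delta)$, and by a few more that depend on $A$. We then show that all other primes together contribute less than the main term. As in \cite{GS}, global hypercontractivity bounds the Fourier mass carried by these primes.

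Two difficulties remain. First, the cancellation supplied by the inverse theorem holds on average over all base points $x$, and its exceptional set may be far larger than $A$. We restrict $A$ to rectangles on which it is spread, in the sense of Kelley, Lovett and Meka \cite{KLM}. There the normalised adjacency operator has bounded Schatten $4$-norm, and interpolation transfers the cancellation to base points in $A$ (Lemma \ref{lem:relative}). Second, the relevant primes vary from row to row and from column to column, and there are too many of them for a union bound. We sort them by the set of points of \eqref{config} that use them. Primes used on one axis only, by exactly one point on each axis, and by three or more points on the two axes together are treated by three different arguments.

The result falls short of a quasipolynomial Bergelson--Leibman theorem in two ways. It needs monomials, because the inverse theorem must be uniform under $y\mapsto qy$; so it improves \cite[Theorem 1.1]{SW} only in that case. It also needs at most two directions, because $A$ is treated as a bipartite graph.

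Section \ref{sec:inverse} records the inverse theorem, which is the only deep input. Section \ref{sec:levels} proves the hypercontractive estimate, and Section \ref{sec:regularity} a regularity lemma. Section \ref{sec:relative} contains the main estimate, from which Theorem \ref{thm:count} is deduced in Section \ref{sec:proof}.

Implied constants, and constants $c,C>0$ that may change from line to line, depend only on the configuration. We may assume $m\geq2$, by adding a point of higher degree if $d_1=1$ (when Theorem \ref{thm:count} is in any case trivial) and of degree one otherwise. An index $i$ is \emph{horizontal} or \emph{vertical} according to $e_i$. Points of $\Z^2$ are also written $(u,v)$.

\section{Inverse theorems}\label{sec:inverse}

The following is a case of \cite[Theorem 4.14]{KMPWW}, in the form given in \cite[Theorem 3.3]{GMZ}. Let $b_1,\dots,b_m$ be the standard basis of $\Z^m$.

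\begin{theorem}[Inverse theorem]\label{thm:inverse}
There is $C\geq1$ with the following property. Let $0<\eta<1/10$ and $M\geq\eta^{-C}$, and let $f_0,\dots,f_m:\Z^m\to\C$ be $1$-bounded, with
\[
\Bigl|\E_{n\in\prod_i[M^{d_i}]}\E_{y\in[M]}f_0(n)\prod_{i=1}^mf_i(n+y^{d_i}b_i)\Bigr|\geq\eta .
\]
Then there is a positive integer $r\leq\eta^{-C}$ such that, for every $1\leq i\leq m$ and every positive integer $\ell\leq\eta^CM$,
\[
\E_{n_k\in[M^{d_k}]\ (k\neq i)}\bigl\|\Pi(f_i1_{n_i\in[2M^{d_i}]})\bigr\|_{\ell^2(n_i)}^2\geq\eta^CM^{d_i}.
\]
Here $\Pi$ averages in $n_i$ over the residue classes modulo $r^{d_i}$ inside each interval $(s(r\ell)^{d_i},(s+1)(r\ell)^{d_i}]$, $s\in\Z$.
\end{theorem}

Suppose that $M\geq\eta^{-3C}$ and take $\ell=\lfloor\eta^{3C}M\rfloor$. The interval containing $2M^{d_i}$ contributes at most $\eta^{2C}M^{d_i}$. Hence, for every $i\geq 1$,
\begin{equation}\label{inverse-conclusion}
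\begin{gathered}
\text{$f_i$ has mean of modulus at least $\eta^C$ on some progression}\\
\text{of step $r^{d_i}b_i$ and length $\ell^{d_i}$.}
\end{gathered}
\end{equation}
This is all that we use.

\begin{lemma}[Periodic form]\label{lem:periodic}
Let $F_1,\dots,F_m:(\Z/q\Z)^2\to\C$ be $1$-bounded and let $n\geq1$. Suppose that for some $i$, on every line parallel to $e_i$, the mean of $F_i$ on every residue class modulo $r$ has modulus at most $1/n$, whenever $r\mid q$ and $r\leq n$. Then
\[
\E_x\Bigl|\E_{y\in\Z/q\Z}\prod_{k=1}^mF_k(x+P_k(y)e_k)\Bigr|\ll n^{-c}.
\]
\end{lemma}

\begin{proof}
Suppose the left side is at least $\eta\in(0,1/10)$, and remove the absolute value with a $1$-bounded function $F_0(x)$. Compose $F_0,\dots,F_m$ with $(n_1,\dots,n_m)\mapsto a+\sum_kc_kn_ke_k$. If $M$ is a large multiple of $q$, averaging over $a$ shows that Theorem \ref{thm:inverse} applies for some $a$. As $M\to\infty$, the mean in \eqref{inverse-conclusion} differs by $o(1)$ from the mean of $F_i$ on a class modulo $\gcd(q,c_ir^{d_i})$. So either $|c_i|\eta^{-Cd}>n$ or $\eta^C\leq1/n$.
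\end{proof}

\begin{lemma}[Two points]\label{lem:two}
Let $q$ be coprime to $c_1\cdots c_m$, let $i\neq k$, and let $n\geq1$. For $\phi,\psi:(\Z/q\Z)^2\to[0,\infty)$,
\[
\E_{x,y}\,\phi(x+P_i(y)e_i)\psi(x+P_k(y)e_k)\ll n^3\|\phi\|_1\|\psi\|_1+n^{-c}\|\phi\|_2\|\psi\|_2 .
\]
The same bound, with $\psi=\phi$, holds for $\E_x|\E_y\phi(x+P_i(y)e_i)|^2$.
\end{lemma}

\begin{proof}
Expand in Fourier series. At most $n^3$ frequencies have order at most $n$, and each contributes at most $\|\phi\|_1\|\psi\|_1$. At any other frequency the average over $y$ is $O(n^{-c})$ by Hua's estimate for complete exponential sums \cite[Theorem 7.1]{Va}. Cauchy--Schwarz and Parseval finish the proof.
\end{proof}

Both lemmas apply to functions of one variable, viewed as constant in the other.

\section{Arithmetic levels}\label{sec:levels}

Let $\eps>0$ be a small constant depending only on the configuration. Constants written $c$ or hidden in $O(\eps)$ do not depend on $\eps$ until it is fixed. Let $L$ be an integer, large in terms of $\eps$; eventually $L\asymp\log(2/\delta)$. Put
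\[
\theta=1/L,\quad\Lambda=2L^6,\quad J=L^7,\quad K=L^8,\quad R=2^{L^9},\quad Y=L^{\lceil10/\eps\rceil}.
\]
A progression is \emph{long} if its length is at least $\exp(L^{C})$, with $C$ large in terms of $\eps$.

Let $\CP$ be a finite set of primes greater than $Y$. For $S\subset\CP$ write $\#S$ for its cardinality, and define
\[
p_S=\prod_{p\in S}p,\qquad \Omega_S=\Z/p_S^K\Z,\qquad |S|=\sum_{p\in S}\Bigl\lfloor\frac{\log p}{\log Y}\Bigr\rfloor .
\]
We call $|S|$ the \emph{weight} of $S$. Then $\#S\leq|S|$ and $Y^{|S|}\leq p_S\leq Y^{2|S|}$, so at most $Y^{2j}$ sets have weight at most $j$.

Regard $\Omega=\Omega_\CP$ as a product probability space. Let $\E_p$ average over the coordinate $p$, and let $D_S=\prod_{p\in S}(1-\E_p)$. Every function $G$ on $\Omega$ is the sum of its orthogonal \emph{components} $G^S=D_S\prod_{p\notin S}\E_pG$. Let $T_\rho$ multiply $G^S$ by $\rho^{\#S}$. The next lemma is a form of the inequality of Keevash, Lifshitz, Long and Minzer \cite{KLLM}.

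\begin{lemma}[Moment inequality]\label{lem:moment}
If $t\geq2$ is even and $G$ takes values in a real Hilbert space, then
\[
\|T_{1/t}G\|_t^t\leq\sum_{S\subset\CP}\E_{z\in\Omega_S}\|D_SG(z,\cdot)\|_2^t .
\]
\end{lemma}

\begin{proof}
Let $a$ be a constant vector and $b$ a random vector of mean zero. The coefficient of $\rho^s$ in $|a+\rho b|^t$ has modulus at most $\binom ts|a|^{t-s}|b|^s$, and has mean zero for $s=1$. For $s\geq2$ we have $|a|^{t-s}|b|^s\leq|a|^{t-2}|b|^2+|b|^t$. Since $\sum_{s\geq2}\binom tst^{-s}<1$,
\[
\E|a+b/t|^t\leq(|a|^2+\E|b|^2)^{t/2}+\E|b|^t .
\]
Apply this in one coordinate $p$ and induct on $\#\CP$. For the first term, use the inductive hypothesis for $G$ viewed as taking values in $L^2(\Omega_{\{p\}})$. This gives the sets $S$ not containing $p$. For the second, use it for $D_{\{p\}}G$ with the coordinate $p$ fixed. This gives the other sets.
\end{proof}

\begin{definition}[Flat function]
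Let $\phi$ be a function on a long progression $\fa$ whose step is coprime to $p_\CP$. Put
\[
\phi_S(z)=p_S^K\,\E_{a\in\fa}\phi(a)1_{a\equiv z\ (\mathrm{mod}\ p_S^K)}\qquad(z\in\Omega_S),
\]
and let $\phi^S=\sum_{S'\subset S}(-1)^{\#(S\setminus S')}\phi_{S'}$ be the components of $\phi_\CP$. We call $\phi$ \emph{flat} if $0\leq\phi\leq e^\Lambda$ and $\phi_S\leq C_0p_S^{3\eps}$ whenever $|S|\leq4mJ$. Here $C_0$ is a large constant depending only on $m$.
\end{definition}

When an integer $j\geq1$ is in play, $X\lesssim X'$ means $X\leq Y^{O(\eps j)}X'$. This absorbs factors $O(1)^j$ and $\Lambda^{O(j)}$. For flat $\phi$ and $|S|\leq j\leq 4mJ$ we have $\|\phi^S\|_\infty\lesssim1$. The following estimate is modelled on the arithmetic level-$d$ inequality of \cite{GS}.

\begin{lemma}[Level inequality]\label{lem:level}
Let $\phi$ be flat, let $1\leq j\leq4mJ$, and let $G=\sum_{|S|\leq j}\mu(S)\phi^S$ with $|\mu(S)|\leq20^{mj}$. Then $\|G\|_\Lambda\lesssim1$, both on $\Omega$ and on $\fa$. In particular there is $\Delta=Y^{O(\eps j)}$ such that, on either space,
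\begin{equation}\label{tail}
\E|G|^a1_{|G|>\Delta}\leq Y^{-Lj}\qquad(1\leq a\leq4m).
\end{equation}
Moreover $\bigl\|\sum_{|S|\leq j}|\phi^S|^2\bigr\|_{L^{\Lambda/2}(\Omega)}\lesssim1$.
\end{lemma}

\begin{proof}
For $|S_0|\leq j$ and $z_0\in\Omega_{S_0}$, let $\Pi_{S_0,z_0}$ be the sum of the components of $\phi_\CP(z_0,\cdot)$ of weight at most $j-|S_0|$. Let $\Xi$ be the largest $L^2$ norm among these functions, and let $\Pi=\Pi_{S_0,z_0}$ be any one of them.

Expanding $D_S$ writes $D_S\Pi(z,\cdot)$ as a signed sum of at most $2^j$ functions. Each is a sum of some of the components of another member of the family. So $\|D_S\Pi(z,\cdot)\|_2\leq2^j\Xi$. Also $\sum_S\|D_S\Pi\|_2^2\leq2^j\Xi^2$. By orthogonality, applying $T_{1/\Lambda}^{-1}$ increases each of these norms by a factor at most $\Lambda^j$. Lemma \ref{lem:moment} therefore gives
\begin{equation}\label{moment}
\|\Pi\|_\Lambda\leq(2\Lambda)^j\Xi,\qquad\text{and likewise}\qquad\|G\|_\Lambda\leq20^{mj}(2\Lambda)^j\Xi .
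\end{equation}

Now let $\Pi$ attain $\Xi$, and let $\fa_0$ be the part of $\fa$ in the class $z_0$. The function $\Pi^\Lambda$ is a sum of $\exp(L^{O(1)})$ terms, each with period and size at most $\exp(L^{O(1)})$. Its mean on $\fa_0$ is thus within $1$ of its mean on $\Omega$. By H\"older's inequality,
\[
\Xi^2=p_{S_0}^K\E_{\fa}\phi1_{\fa_0}\Pi
\leq\phi_{S_0}(z_0)^{1-1/\Lambda}\bigl(2e^\Lambda\E_{\fa_0}\Pi^\Lambda\bigr)^{1/\Lambda}\lesssim\Xi+1 .
\]
Hence $\Xi\lesssim1$. The bound for $G$ on $\Omega$ follows from \eqref{moment}, and on $\fa$ from the same equidistribution. Markov's inequality gives \eqref{tail}. For the last claim, take the $\mu(S)$ to be independent random signs and use Jensen's inequality.
\end{proof}

\section{A regularity lemma}\label{sec:regularity}

Let $N=N_0^d$, where $N_0$ is a power of two exceeding $\exp(L^C)$ for a sufficiently large $C$. Put $N_t=N_0/R^t$ and $W=\prod_{p\leq Y}p$.

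\begin{definition}[Cells]
For a squarefree multiple $w$ of $W$ and an integer $0\leq t\leq3L^2J$, let $\CB(w,t)$ be the partition of $[0,N)\cap\Z$ into the residue classes modulo $w^{Kdt}$ inside the intervals $[sN_t,(s+1)N_t)$. A \emph{cell} of $\CB(w,t)$ is a product of two of its atoms.
\end{definition}

Increasing $t$, or replacing $w$ by a multiple, refines the partition.

\begin{lemma}[Regularity lemma]\label{lem:regularity}
Let $A\subset[0,N)^2$ have density at least $2e^{-L}$. Then there are $w\leq\exp(L^{O(1)})$, $t_0\leq2L^2J$, a family of \emph{selected} cells of $\CB(w,t_0)$ whose union has density $\beta\geq e^{-2L^5}$, and a function $0\leq F\leq e^{3L^2}$ with the following properties.

The function $F$ is supported on the points of $A$ in selected cells, and $\E_{[0,N)^2} F\geq\beta/2$. On each selected cell,
\[
F(u,v)=\alpha^{-1}1_B(u,v)g(u)h(v),
\]
where $B$ is a set, $e^{-2L}\leq\alpha\leq1$, and $g,h$ take values in $[0,e^{2L^2}]$ and have mean at most $1$. Finally, let $n$ be squarefree and coprime to $w$, let $t_0\leq t\leq t_0+J$, and let $\fa,\fb$ be unions of atoms of $\CB(wn,t)$ with $\fa\times\fb$ inside this cell. Then
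\begin{gather}
\E_\fa g\ll n^\eps,\qquad\E_\fb h\ll n^\eps,\label{R1}\\
\E_{u'\in\fa}F(u',v)\ll n^{3\eps}h(v),\qquad\E_{v'\in\fb}F(u,v')\ll n^{3\eps}g(u),\label{R2}\\
\E_{\fa\times\fb}F1_{U\times V}\ll n^\eps\bigl(\E_\fa g1_U\cdot\E_\fb h1_V\bigr)^{1-\theta}\label{R3}
\end{gather}
for all $(u,v)\in\fa\times\fb$, $U\subset\fa$ and $V\subset\fb$, with absolute implied constants.
\end{lemma}

\begin{proof}
Define the \emph{value} of a cell $\mathcal C$ to be the maximum of
\[
\frac{|A\cap(U\times V)|}{(|U||V|)^{1-\theta}|\mathcal C|^\theta}
\]
over nonempty product sets $U\times V\subset\mathcal C$. It lies between the density of $A$ on $\mathcal C$ and $1$. Let $\Psi(w,t)$ be the maximum over $\lambda$ of $\lambda\beta^{1/L^4}$, where $\beta$ is the density of the union of the cells of $\CB(w,t)$ with value at least $\lambda$. Then $\Psi\leq1$ and $\Psi(W,0)\geq e^{-2L}$. Choose $(w,t_0)$ to maximise
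\[
\Psi(w,t)\,w^{-\theta\eps/2}e^{-\theta t/J},
\]
let $\lambda,\beta$ attain $\Psi(w,t_0)$, and select the cells of value at least $\lambda$. Comparison with $(W,0)$ gives $\lambda\geq e^{-2L}$ and the stated bounds on $w$, $t_0$ and $\beta$.

For $n,t$ as in the statement, call a cell of $\CB(wn,t)$ \emph{bad} if its value exceeds $\lambda(e^2n^\eps)^\theta$. By maximality, the bad cells have total density at most
\begin{equation}\label{bad}
\beta(en^{\eps/2})^{-L^3}\leq\beta e^{-L^3}n^{-2}.
\end{equation}

In each selected cell fix $U_0\times V_0$ attaining the value. Let $\alpha$ be the density of $A$ on it. Let $g$ and $h$ be $1_{U_0}$ and $1_{V_0}$, normalised to have mean one on the sides of the cell. Put $F_0=\alpha^{-1}1_Agh$ on the selected cells and $F_0=0$ elsewhere. Since the value is at least $e^{-2L}$, we have $\alpha\geq e^{-2L}$ and $gh\leq e^{2L^2}$. Also $\E F_0=\beta$. On a cell $\fa\times\fb$ of $\CB(wn,t)$ that lies in a selected cell and is not bad, the definitions give
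\begin{equation}\label{rectangle}
\E_{\fa\times\fb}F_01_{U\times V}\leq(e^2n^\eps)^\theta\bigl(\E_\fa g1_U\cdot\E_\fb h1_V\bigr)^{1-\theta}.
\end{equation}
We obtain $F$ from $F_0$ by making three deletions for each pair $(n,t)$. Masses below are those of $F_0$, divided by $N^2$.

First, delete the bad cells. By \eqref{bad} their mass is at most $\beta e^{3L^2-L^3}n^{-2}$.

Second, in each selected cell, delete the strip above every atom $\fa$ with $\E_\fa g>e^6n^\eps$, and at the end replace $g$ by zero on $\fa$. Do the same for $h$. Removing one element from $U_0$ cannot increase the value, so every $u\in U_0$ has at least $(1-\theta)\alpha|V_0|$ neighbours in $V_0$. Hence $F_0$ has mean at least $(1-\theta)\E_\fa g$ on the strip. By \eqref{rectangle} and concavity, the cells that are not bad contribute at most $e^{-4\theta}\E_\fa g\leq(1-2\theta)\E_\fa g$ to this mean. So at least a proportion $\theta$ of the mass of the strip is in bad cells. This deletion therefore costs at most $2L$ times as much as the first.

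Third, in each remaining cell $\fa\times\fb$, let $V$ be the set of $v$ for which $\E_{u\in\fa}F_0(u,v)>e^{20}n^{3\eps}h(v)$, and delete $\fa\times V$. Do the same with the coordinates exchanged. With $\sigma=\E_\fb h1_V$, \eqref{rectangle} gives
\[
e^{20}n^{3\eps}\sigma\leq\E_{\fa\times\fb}F_01_{\fa\times V}\leq e^6n^\eps\sigma^{1-\theta}.
\]
Thus $\sigma\leq(e^{14}n^{2\eps})^{-L}$, and the middle quantity is at most $e^{-L}n^{-2}$.

Summing over $n$ and $t$, the total mass deleted is $O(\beta Je^{-L})\leq\beta/2$. Now \eqref{R1}--\eqref{R3} hold for single atoms. They extend to unions of atoms by linearity and concavity.
\end{proof}

\section{A relative Weyl estimate}\label{sec:relative}

Keep the objects of Lemma \ref{lem:regularity}, and let $\CP$ be the set of primes $p\nmid w$ of weight at most $J$. Fix $t_0<t\leq t_0+J$ and a cell $\fa\times\fb$ of $\CB(w,t)$ inside a selected cell. In this section $F$ may also be replaced by its restriction to any set, as this preserves \eqref{R1}--\eqref{R3}.

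Suppose we are given a flat function $\phi_{i,v}$ for each horizontal $i$ and each $v\in\fb$, and a flat function $\phi_{i,u}$ for each vertical $i$ and each $u\in\fa$. Their dependence on $v$ and $u$ is arbitrary. For a tuple $\bS=(S_1,\dots,S_m)$ of subsets of $\CP$ and $y\in\Omega$, put
\[
H_\bS=\prod_{i\text{ hor.}}\phi_{i,v}^{S_i}(u+P_i(y)),\quad
H'_\bS=\prod_{i\text{ vert.}}\phi_{i,u}^{S_i}(v+P_i(y)),\quad
Z_\bS(u,v)=\E_{y\in\Omega}H_\bS H'_\bS .
\]

\begin{proposition}[Relative Weyl estimate]\label{prop:main}
If $0\leq j_1,\dots,j_m\leq J$ and $j=j_1+\dots+j_m\geq1$, then
\[
\Bigl|\E_{\fa\times\fb}F\sum_{|S_1|=j_1,\dots,|S_m|=j_m}Z_\bS\Bigr|\leq Y^{-cj}.
\]
\end{proposition}

\subsection{Transference to the sparse graph}

By \eqref{R2}, the function $F(\cdot,v)/h(v)$ is flat on $\fa$ whenever $h(v)>0$. Let $\psi(z;v)$ be a function of $z\in\Omega$ and $v\in\fb$. If $\psi$ is a sum of nonnegative functions, each depending on $z$ through a set of coordinates of weight at most $4j$, then flatness and \eqref{R1} give
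\begin{equation}\label{transfer1}
\E_{\fa\times\fb}F(u,v)\psi(u;v)\lesssim\max_v\E_{z\in\Omega}\psi(z;v).
\end{equation}
If instead all components of $\psi(\cdot;v)$ have weight at most $2j$, then Lemma \ref{lem:level} and Cauchy--Schwarz give
\begin{equation}\label{transfer2}
|\E_{\fa\times\fb}F(u,v)\psi(u;v)|\lesssim\max_v\|\psi(\cdot;v)\|_2 .
\end{equation}
Both statements also hold with the coordinates exchanged.

Next let $Q\subset T\subset\CP$ with $|T|\leq j$, and fix the residues of $u$ and $v$ in $\Omega_{T\setminus Q}$. For $x=(x_1,x_2)\in\Omega_Q^2$, let $\fa_{x_1}\times\fb_{x_2}$ be the part of the cell with these residues and with $(u,v)\equiv x$. Give $\fa_{x_1}$ and $\fb_{x_2}$ the measures with densities $g$ and $h$ with respect to the uniform probability measures. Their total masses are $\lesssim1$, by \eqref{R1}. Integrating \eqref{R3} over level sets shows that, for $\chi,\chi'\geq0$,
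\begin{equation}\label{strong}
\E_{\fa_{x_1}\times\fb_{x_2}}F(u,v)\chi(u)\chi'(v)\lesssim\|\chi\|_{L^{3/2}(g)}\|\chi'\|_{L^{3/2}(h)} .
\end{equation}
For functions $a(v)$ and $b(u)$, write $\|a\|^2=\E_{x_2}\E_{\fb_{x_2}}ha^2$ and $\|b\|^2=\E_{x_1}\E_{\fa_{x_1}}gb^2$.

\begin{lemma}[One modulus]\label{lem:relative}
Let $\Phi_{i,v}$ (for horizontal $i$) and $\Phi_{i,u}$ (for vertical $i$) be functions on $\Omega_Q$, with $\prod_i\|\Phi_{i,v}\|_\infty\leq a(v)$ and $\prod_i\|\Phi_{i,u}\|_\infty\leq b(u)$. Suppose that, for one index $i$, all the functions with that index have mean zero in every coordinate of $Q$. Put
\[
\zeta_x(u,v)=\E_{y\in\Omega_Q}\prod_{i\text{ \rm hor.}}\Phi_{i,v}(x_1+P_i(y))\prod_{i\text{ \rm vert.}}\Phi_{i,u}(x_2+P_i(y)).
\]
Then $\E_x|\E_{\fa_{x_1}\times\fb_{x_2}}F\zeta_x|\lesssim Y^{-c|Q|}\|a\|\|b\|$.
\end{lemma}

\begin{proof}
For fixed $x$, view $f=\alpha^{-1}1_B$ and $\zeta_x$ as kernels of operators from $L^2(h)$ to $L^2(g)$. Write $\|\cdot\|_{(p)}$ for the Schatten $p$-norm. By \eqref{R2}, the neighbourhood in $B$ of any vertex of positive measure has measure $\lesssim\alpha$. Apply \eqref{R3} to the neighbourhoods of $v$ and $u$. This gives
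\[
\iint f(u',v)f(u,v')f(u',v')\,du'\,dv'\lesssim\alpha^{-2}\alpha^{2(1-\theta)}\leq e^4 .
\]
Multiplying by $f(u,v)$ and integrating, we get $\|f\|_{(4)}\lesssim1$. H\"older's inequality for Schatten norms now yields
\begin{equation}\label{schatten}
|\E_{\fa_{x_1}\times\fb_{x_2}}F\zeta_x|\lesssim\|\zeta_x\|_{(4/3)}\leq\|\zeta_x\|_{(1)}^{1/2}\|\zeta_x\|_{(2)}^{1/2}.
\end{equation}
Let $\bar a(x_2)$ and $\bar b(x_1)$ be the $L^2$ norms of $a$ on $\fb_{x_2}$ and of $b$ on $\fa_{x_1}$. Since $\zeta_x$ is an average of rank one kernels, $\|\zeta_x\|_{(1)}\leq\bar a\bar b$.

Independently for each residue, choose $v(x_2)\in\fb_{x_2}$ with probability proportional to $ha^2$, and $u(x_1)\in\fa_{x_1}$ with probability proportional to $gb^2$. Then
\[
\|\zeta_x\|_{(2)}=\bar a\bar b\,s(x),\qquad s(x)^2=\E\Bigl|\frac{\zeta_x(u(x_1),v(x_2))}{a(v(x_2))b(u(x_1))}\Bigr|^2 .
\]
For every outcome, the quotient is an average of the kind in Lemma \ref{lem:periodic}. The functions are $1$-bounded multiples of $\Phi_{i,v(x_2)}(x_1)$ and $\Phi_{i,u(x_1)}(x_2)$, normalised line by line, and taken to be zero on lines where $\bar a$ or $\bar b$ vanishes. One of them has mean zero on every class modulo every divisor $r<p_Q$ of $p_Q^K$. Hence $\E_xs(x)^2\ll Y^{-c|Q|}$. By \eqref{schatten} and Cauchy--Schwarz, the quantity to be bounded is
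\[
\lesssim\E_x\bar a(x_2)\bar b(x_1)s(x)^{1/2}\leq\|a\|\|b\|(\E_xs(x))^{1/2}.\qedhere
\]
\end{proof}

\subsection{Summing over the primes}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Choose positive constants $\gamma_3,\gamma_2,\gamma_1,\gamma_0,\eps$ in this order, each small enough in terms of the configuration and the earlier ones. All tuples below have $|S_i|=j_i$. Let $S_i^*$ be the set of primes in $S_i$ that lie in no $S_k$ with $e_k\neq e_i$. Call $\bS$ \emph{balanced} if $|S_i^*|<\gamma_0j$ for all $i$.

\medskip
\noindent\emph{Step 1: unbalanced tuples.}
Sort these by the least $i$ with $|S_i^*|\geq\gamma_0j$. We must then bound $m$ sums with weights $\prod_k\tau_k(S_k^*)$. Here each $\tau_k$ takes values in $\{0,1\}$, and $\tau_i$ vanishes on sets of weight less than $\gamma_0j$. By symmetry assume that $i$ is horizontal.

We first separate the variables $S_1,\dots,S_m$. Let $\xi$ equal $0$ with probability $1/2$, and otherwise equal $6e^{\sqrt{-1}\vartheta}$, where $\vartheta$ has density $1+4\sum_{a=1}^m6^{-a}\cos a\vartheta$ on the circle. Then $\E\xi^a=1$ for $1\leq a\leq m$. Take independent copies $\xi_{k,p}$ for $k\in[m]$ and $p\in\CP$. Put $\CR_k=\{p:\xi_{k,p}=0\}$ and
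\[
\mu_k(S)=\sum_{S'\subset S}(-1)^{\#(S\setminus S')}2^{\#S'}\tau_k(S').
\]
Then $\E\mu_k(S\cap\CR_k)=\tau_k(S)$ for every $S$. Consequently
\[
\E\Bigl[\mu_k(S_k\cap\CR_k)\prod_{k':\,e_{k'}\neq e_k}\ \prod_{p\in S_{k'}}\xi_{k,p}\Bigr]=\tau_k(S_k^*).
\]
Indeed, the double product has mean one and vanishes unless $S_k\cap\CR_k=S_k^*\cap\CR_k$, and it is independent of $S_k^*\cap\CR_k$.

Multiply these identities over $k$. The weighted sum of the $Z_\bS$ becomes an average of expressions $\E_yHH'$, where
\[
H=\prod_{k\text{ hor.}}G_{k,v}(u+P_k(y)),\qquad H'=\prod_{k\text{ vert.}}G_{k,u}(v+P_k(y)),
\]
and each $G$ is of the form in Lemma \ref{lem:level}. Write $\CR=\CR_i$. Then $H'$ does not depend on the coordinates $y_\CR$, and every component of $G_{i,v}$ has $|S\cap\CR|\geq\gamma_0j$. In particular
\begin{equation}\label{split}
|\E_yHH'|\leq\|\E_{y_\CR}H\|_{L^2(y)}\|H'\|_{L^2(y)}.
\end{equation}

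Fix $v$, and let $u$ and $y$ be uniform in $\Omega$. We claim that
\begin{equation}\label{oneaxis}
\|\E_{y_\CR}H\|_{L^4(u,y)}\lesssim Y^{-c\gamma_0j}.
\end{equation}
By \eqref{tail} and H\"older's inequality, we may replace each $G_{k,v}$ by $G_{k,v}1_{|G_{k,v}|\leq\Delta}$. Fix $u$ and $y$ outside $\CR$, and let $n=Y^{\gamma_0j}/2$. Before truncation, $G_{i,v}$ has mean zero on each class in $\Omega_\CR$ with modulus at most $n$. After truncation these means are at most $1/n$, for all but a proportion $n^2Y^{-Lj}$ of the fixed coordinates, by \eqref{tail} and Markov's inequality. Lemma \ref{lem:periodic} then gives \eqref{oneaxis}.

Also $\|H'\|_{L^4(v,y)}\lesssim1$ for fixed $u$. Apply Cauchy--Schwarz to \eqref{split}, and \eqref{transfer2} to the square of each factor. The unbalanced tuples contribute $\lesssim Y^{-c\gamma_0j}$.

\medskip
From now on all tuples are balanced, and we bound them one at a time. Given the horizontal entries of $\bS$, the number of choices for the vertical entries is at most
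\[
\Gamma=(2^jY^{2\gamma_0j})^m,
\]
and conversely. For $Q\subset\CP$ define
\[
W_i(Q;z)=\sum_{S\supset Q,\ |S|=j_i}|\phi_i^S(z)|^2,\qquad\pi_i(Q)=\E_{z\in\Omega}W_i(Q;z).
\]
These depend on $v$ if $i$ is horizontal, and on $u$ if $i$ is vertical. We have $\sum_QW_i(Q;z)\leq2^jW_i(\emptyset;z)$. So Lemma \ref{lem:level} gives
\begin{equation}\label{square}
\Bigl\|\sum_QW_i(Q;\cdot)\Bigr\|_{\Lambda/2}\lesssim1,\qquad\sum_Q\pi_i(Q)\lesssim1,\qquad\sum_Q\|W_i(Q;\cdot)\|_2^2\lesssim1 .
\end{equation}
By H\"older's inequality, for every $v$,
\begin{equation}\label{l2}
\sum_\bS\E_{u,y\in\Omega}|H_\bS|^2\lesssim\Gamma,
\end{equation}
and likewise for $H'_\bS$. For nonempty $I\subset[m]$, let $Q_I=Q_I(\bS)$ be the set of primes that lie in $S_i$ exactly for $i\in I$. Call $I$ \emph{mixed} if it contains indices of both kinds. If $I$ is not mixed, then $|Q_I|<\gamma_0j$.

\medskip
\noindent\emph{Step 2: tuples with $|Q_I|\geq\gamma_1j$ for some mixed pair $I=\{i,k\}$.}
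Say $i$ is horizontal. Put $Q=Q_I$ and $T=S_1\cup\dots\cup S_m$, and fix the residues of $u$, $v$ and $y$ in $\Omega_{T\setminus Q}$. Only the factors $i$ and $k$ involve primes of $Q$. So
\[
H_\bS=\Phi_v(x_1+P_i(y_Q)),\qquad H'_\bS=\Phi'_u(x_2+P_k(y_Q)),
\]
where $\Phi_v$ and $\Phi'_u$ have mean zero in each coordinate of $Q$. Put $a(v)=\|\Phi_v\|_2$ and $b(u)=\|\Phi'_u\|_2$. For $\lambda\geq1$ split
\[
\Phi_v=\Phi_v^\flat+\Phi_v^\sharp,\qquad\Phi_v^\flat=D_Q\bigl(\Phi_v1_{|\Phi_v|\leq\lambda a(v)}\bigr).
\]
Both parts have $L^2$ norm at most $a(v)$. Also $\|\Phi^\flat_v\|_\infty\lesssim\lambda a(v)$ and $\|\Phi_v^\sharp\|_{3/2}\lesssim\lambda^{-1/3}a(v)$. Split $\Phi'_u$ in the same way.

By Lemma \ref{lem:relative}, the two bounded parts together contribute $\lesssim\lambda^2Y^{-c|Q|}\|a\|\|b\|$. Consider next $\Phi^\sharp_v$ paired with either part of $\Phi'_u$. By \eqref{strong}, the contribution is
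\[
\lesssim\E_{x,y_Q}\,\psi(x_1+P_i(y_Q),x_2)\,\psi'(x_1,x_2+P_k(y_Q)).
\]
Here $\psi(z,x_2)$ is the $L^{3/2}(h)$ norm of $v\mapsto\Phi^\sharp_v(z)$ on $\fb_{x_2}$, and $\psi'$ is defined analogously. By H\"older's inequality, $\|\psi\|_1\lesssim\lambda^{-1/3}\|a\|$, $\|\psi\|_2\lesssim\|a\|$ and $\|\psi'\|_2\lesssim\|b\|$. Lemma \ref{lem:two} with $n=\lambda^{1/12}$ bounds the contribution by $\lesssim\lambda^{-c}\|a\|\|b\|$. The last case is symmetric.

Take $\lambda$ to be a small power of $Y^{|Q|}$, and average over the fixed residues. Since $\fa$ and $\fb$ are long, their residue classes have almost equal sizes. Cauchy--Schwarz gives
\[
|\E_{\fa\times\fb}FZ_\bS|\lesssim Y^{-c\gamma_1j}\bigl(\E_{v\in\fb}h(v)\E_{u,y\in\Omega}|H_\bS|^2\bigr)^{1/2}\bigl(\E_{u\in\fa}g(u)\E_{v,y\in\Omega}|H'_\bS|^2\bigr)^{1/2}.
\]
By \eqref{l2}, these tuples contribute $\lesssim\Gamma Y^{-c\gamma_1j}$ in total.

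\medskip
\noindent\emph{Step 3: mixed sets $I$ with at least three elements.}
We show that $Q_I$ may be confined to a short list depending on neither $u$ nor $v$. By symmetry, suppose that $I$ contains distinct horizontal indices $i,i'$ and a vertical index $k$. Put
\[
V_Q=\{v\in\fb:\pi_i(Q)>Y^{-\gamma_1j}\},\qquad U_Q=\{u\in\fa:\pi_k(Q)>Y^{-\gamma_2j}\},
\]
and let $\mathcal L_I=\{Q:\E_\fb h1_{V_Q}>Y^{-\gamma_3j}\}$. By \eqref{square}, each $v$ lies in $\lesssim Y^{\gamma_1j}$ of the sets $V_Q$, and each $u$ lies in $\lesssim Y^{\gamma_2j}$ of the sets $U_Q$. In particular $\#\mathcal L_I\lesssim Y^{2\gamma_3j}$. We claim that
\begin{equation}\label{unpopular}
\sum_{\bS:\ Q_I\notin\mathcal L_I}\E_{\fa\times\fb}F\,\E_y|H_\bS H'_\bS|\lesssim\Gamma Y^{-c\gamma_1j}.
\end{equation}
Write $Q=Q_I$, and split $(u,v)$ into the three cases below. In each case apply Cauchy--Schwarz in $(\bS,u,v,y)$, attaching the indicator of the case to one of $|H_\bS|^2$ and $|H'_\bS|^2$. The sum involving the other is $\lesssim\Gamma$, by \eqref{transfer1} and \eqref{l2}.

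(a) \emph{$v\notin V_Q$.} Attach the indicator to $|H_\bS|^2$. By \eqref{transfer1} we may fix $v$ and take $u$ uniform in $\Omega$. The sum over $\bS$ is at most $\Gamma XX'$, where
\[
X=\sum_{Q:\,v\notin V_Q}W_i(Q;u+P_i(y))W_{i'}(Q;u+P_{i'}(y))
\]
and $X'$ is the product of $W_l(\emptyset;u+P_l(y))$ over the other horizontal $l$. Lemma \ref{lem:two} and \eqref{square} give $\E X\lesssim n^3Y^{-\gamma_1j}+n^{-c}$, and we take $n=Y^{\gamma_1j/4}$. Also $\E XX'^2\lesssim1$. By Cauchy--Schwarz, $\E XX'\lesssim Y^{-c\gamma_1j}$.

(b) \emph{$v\in V_Q$ and $u\notin U_Q$.} Attach the indicator to $|H'_\bS|^2$. The sum over $\bS$ is at most $\Gamma XX'$, where now
\[
X=\sum_{Q:\,v\in V_Q,\ u\notin U_Q}W_k(Q;v+P_k(y))
\]
and $X'$ is the product of $W_l(\emptyset;v+P_l(y))$ over the other vertical $l$. Dropping the conditions on $Q$ and using \eqref{transfer1}, we get $\E F\E_yXX'^2\lesssim1$. Cauchy--Schwarz in $Q$ gives
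\[
(\E_yX)^2\lesssim Y^{\gamma_1j}\sum_{Q:\,u\notin U_Q}\bigl(\E_yW_k(Q;v+P_k(y))\bigr)^2 .
\]
So \eqref{transfer1}, Lemma \ref{lem:two} and \eqref{square} yield
\[
\E F(\E_yX)^2\lesssim Y^{\gamma_1j}(n^3Y^{-\gamma_2j}+n^{-c}).
\]
Take $n=Y^{\gamma_2j/4}$. Since $\E_{\fa\times\fb}F\ll1$, two more applications of Cauchy--Schwarz give $\E F\E_yXX'\lesssim Y^{-\gamma_1j}$.

(c) \emph{$(u,v)\in U_Q\times V_Q$.} Let $E$ be the union of these rectangles over $Q\notin\mathcal L_I$. By \eqref{R1}, \eqref{R3} and H\"older's inequality,
\[
\E F1_E\ll Y^{-\gamma_3j/2}\sum_Q(\E_\fa g1_{U_Q})^{3/4}(\E_\fb h1_{V_Q})^{1/4}\lesssim Y^{(\gamma_2-\gamma_3/2)j}.
\]
Also $\E F(\sum_\bS\E_y|H_\bS|^2)^2\lesssim\Gamma^2$, by \eqref{transfer1} and \eqref{square}. Cauchy--Schwarz gives $\E F1_E\sum_\bS\E_y|H_\bS|^2\lesssim\Gamma Y^{-\gamma_1j}$. This proves \eqref{unpopular}.

\medskip
\noindent\emph{Step 4: the remaining tuples.}
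Every $Q_I$ now either has weight less than $\gamma_1j$ or lies in $\mathcal L_I$. The sets $Q_I$ determine $\bS$, so $\lesssim Y^{2^{m+1}\gamma_3j}$ tuples remain. Choose $i$ with $j_i\geq j/m$. For each tuple take $Q=S_i$ and $T=S_1\cup\dots\cup S_m$, fix the residues of $u,v,y$ in $\Omega_{T\setminus Q}$, and apply Lemma \ref{lem:relative} with $a,b\lesssim1$. Each tuple contributes $\lesssim Y^{-cj}$, with $c$ independent of $\gamma_3$.

By the order in which the constants were chosen, each of the four steps gives a total of at most $Y^{-c'j}$ for some $c'>0$. The proposition follows.
\end{proof}

\section{Quasipolynomial bound in the density result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Translate $A$ and enlarge $N$ by a bounded factor. We are then in the setting of Lemma \ref{lem:regularity}, with $L=\log(2/\delta)+O(1)$. Let $\nu$ be the probability measure proportional to $F$, let $\CP$ be as in Section \ref{sec:relative}, and put $\kappa=1/(100m)$.

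\medskip
\noindent\emph{Step 1: choice of scale.}
Let $\CB_i(t)$ be the partition of $[0,N)^2$ obtained by cutting each line parallel to $e_i$ into residue classes modulo $w^{Kd_it}$ inside consecutive intervals of length $N_t^{d_i}$. Let $\mathcal E_i(t)$ be $\log\#\CB_i(t)$ minus the entropy of $\CB_i(t)$ under $\nu$. Since $F/\E F\leq2e^{3L^2}/\beta$, we have $0\leq\mathcal E_i(t)\leq\Lambda$.

Each atom of $\CB_i(t)$ contains the same number of atoms of $\CB_i(t+1)$. Let $\bar\nu_i$ share the $\nu$-mass of the former equally among the latter. Then $\mathcal E_i(t+1)-\mathcal E_i(t)$ is the relative entropy of $\nu$ with respect to $\bar\nu_i$ on $\CB_i(t+1)$. For some $t_0\leq t<t_0+J$, these differences sum to at most $m\Lambda/J=2m/L$. Fix this $t$, and call the atoms of $\CB_i(t+1)$ \emph{windows}. By Pinsker's inequality, $\nu$ and $\bar\nu_i$ differ by $O(L^{-1/2})$ on every union of windows. Put
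\[
q=w^{Kt},\qquad M=\Bigl\lfloor\frac{\kappa N_t}{q\max_i|c_i|}\Bigr\rfloor\geq N^{1/d}\exp(-L^{O(1)}).
\]

On each selected cell, let $F^{(i)}(u,v)$ be $h(v)$ if $i$ is horizontal and $g(u)$ if $i$ is vertical. Set it to zero elsewhere, so that $\E F^{(i)}\leq\beta$. Call a window \emph{good} if the mean of $F$ on it is at least $\kappa\beta$, and at least $\kappa$ times the mean of $F^{(i)}$. The other windows have $\nu$-mass at most $4\kappa$. We claim that for each $i$ and each $y\in[M]$,
\begin{equation}\label{good}
\nu\{x:\ x+P_i(qy)e_i\text{ is not in a good window}\}\leq11\kappa .
\end{equation}
A window is specified by a line, a residue class and an interval. The shift $P_i(qy)$ moves the class by a fixed amount, and the index of the interval by one of two fixed amounts. This gives two injective maps on windows. The shift is a multiple of $q^{d_i}$ of size at most $\kappa N_t^{d_i}$. So each map keeps all windows, apart from a set of $\bar\nu_i$-mass at most $\kappa+2/R$, inside their atom of $\CB_i(t)$, where it preserves $\bar\nu_i$. The left side of \eqref{good} is therefore at most $2(\kappa+4\kappa)+O(L^{-1/2})$, as claimed.

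On each good window, let $F_i$ be $F$ divided by its mean there. Set $F_i=0$ elsewhere. Then $F_i\leq e^\Lambda$, and $F_i$ is supported on $A$. Along its line, a window is a union of atoms of $\CB(w,t+1)$, on each of which $F^{(i)}$ is constant. Applying \eqref{R2} on these atoms with $n=p_S$ shows that $F_i$ is flat on every window.

\medskip
\noindent\emph{Step 2: minor arcs.}
For functions on $\Z^2$ define
\[
\Theta(f_1,\dots,f_m)=\E_{x\in[0,N)^2}F(x)\,\E_{y\in[M]}\prod_{i=1}^mf_i(x+P_i(qy)e_i).
\]
On each window let $\tilde F_i=\sum_{|S|\leq J}\phi^S$, where $\phi$ is the restriction of $F_i$ to that window. Set $\tilde F_i=0$ outside $[0,N)^2$. We show that
\begin{equation}\label{minor}
|\Theta(F_1,\dots,F_m)-\Theta(\tilde F_1,\dots,\tilde F_m)|\leq\beta/20 .
\end{equation}
Take $\Delta=Y^{O(\eps J)}$ as in \eqref{tail}, with $\Delta\geq e^\Lambda$, and put $F_i^\flat=\tilde F_i1_{|\tilde F_i|\leq\Delta}$. Since $|\tilde F_i|\leq Y^{3J}$, \eqref{tail} shows that replacing every $\tilde F_i$ by $F_i^\flat$ changes $\Theta$ by at most $Y^{-J}$.

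Let $r'\leq Y^J$ be coprime to $w$. Its set of prime factors has weight at most $J$, and $2^K\geq Y^J$. So on the intersection of a window with a class modulo $r'$, the functions $F_i$ and $\tilde F_i$ have the same mean, up to a negligible error from equidistribution. By \eqref{tail}, $F_i-F_i^\flat$ has mean $O(Y^{-J})$ on every such set.

Now telescope. It is enough to bound $\Theta(f_1,\dots,f_m)$ when all $|f_k|\leq2\Delta$ and some $f_i$ equals $F_i-F_i^\flat$. Suppose that its modulus is at least $9\eta(2\Delta)^{m+1}$, where $\eta=Y^{-c_*J}$ and $c_*>0$ is small and independent of $\eps$. Divide $F$ and the $f_k$ by $2\Delta$, and compose them with
\[
(n_1,\dots,n_m)\mapsto a+\sum_kc_kq^{d_k}n_ke_k .
\]
The sum over $a\in\Z^2$ of the averages in Theorem \ref{thm:inverse} is $N^2\Theta/(2\Delta)^{m+1}$, and at most $9N^2$ values of $a$ contribute. So the theorem applies for some $a$. By \eqref{inverse-conclusion}, $F_i-F_i^\flat$ has mean of modulus at least $\eta^C$ on a progression of step $c_i(qr)^{d_i}e_i$. For small $c_*$ we have $|c_i|r^{d_i}\leq Y^J$, and the progression spans an interval of length at least $(Y^{-J}N_t)^{d_i}$.

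The intervals defining windows have length $(N_t/R)^{d_i}$. Also, the part of $c_ir^{d_i}$ composed of primes dividing $w$ divides $w^K$. So, apart from a proportion $O(Y^{-J})$, the progression is a union of sets of the kind just considered and of points outside $[0,N)^2$. The mean is therefore $O(\Delta Y^{-J})<\eta^C$, a contradiction. The difference in \eqref{minor} is thus at most $Y^{-c_*J+O(\eps J)}$, which is less than $\beta/20$.

\medskip
\noindent\emph{Step 3: major arcs.}
Fix $x$. The range $[M]$ splits into $\exp(L^{O(1)})$ progressions of step $w^{Kd}$, on each of which the windows containing the points $x+P_i(qy)e_i$ are constant. On each progression, $qy$ is equidistributed to the moduli $p_S^K$, which are coprime to $w$. Hence, up to an error $\exp(L^{O(1)})/M\leq\beta/20$,
\[
\Theta(\tilde F_1,\dots,\tilde F_m)=\E_{y_0\in[M]}\E_xF(x)\sum_{|S_1|,\dots,|S_m|\leq J}Z_\bS(x).
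\]
Here $Z_\bS(x)$ is formed from the restrictions of the $F_i$ to the windows containing $x+P_i(qy_0)e_i$. A point outside the box is given the zero function.

The term with all $S_i$ empty is $1$ if these windows are all good, and $0$ otherwise. By \eqref{good} it contributes at least $(1-11m\kappa)\beta/2\geq2\beta/5$.

For the other terms, fix $y_0$ and a cell $\fa\times\fb$ of $\CB(w,t+1)$ inside a selected cell. Cut each of $\fa$ and $\fb$ into at most $m+1$ intervals, so that on each of the resulting rectangles the horizontal windows depend only on $v$ and the vertical windows only on $u$. Proposition \ref{prop:main} applies to the restriction of $F$ to each rectangle. The total contribution of these terms is at most
\[
(m+1)^2\beta\sum_{j\geq1}(j+1)^mY^{-cj}\leq\beta/20 .
\]

Altogether $\Theta(F_1,\dots,F_m)\geq\beta/4$. The functions $F,F_1,\dots,F_m$ are supported on $A$ and bounded by $e^\Lambda$. So $A$ contains \eqref{config} for at least
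\[
\tfrac14\beta e^{-(m+1)\Lambda}N^2M\geq\exp(-L^{O(1)})N^{2+1/d}
\]
pairs $(x,y)$. This proves Theorem \ref{thm:count}, and with it Theorem \ref{thm:density}.
\end{proof}

\end{document}
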